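\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\Ex}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\renewcommand{\O}{\mathcal O}
\newcommand{\N}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\g}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
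\newcommand{\fr}{\mathfrak r}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\be}{\mathbf e}
\newcommand{\br}{\mathbf r}

\begin{document}
\title[A quasi-polynomial bound for $K_2$]{A quasi-polynomial bound for $K_2$ of rings of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F\neq\Q$ be a number field with absolute discriminant $D$. Soul\'e
conjectured that, in fixed degree, the order of $K_2(\O_F)$ is bounded by a
power of $D$, while the general bounds in the literature are exponential in a
power of $D$. We prove that $\log|K_2(\O_F)|\le C(\log D)^C$ with an absolute
constant $C$. The degree and the signature are arbitrary, and no prime is
inverted. The proof constructs Steinberg relations by the circle method. It
uses a lower bound for the number of small prime ideals, which follows from
the recently obtained zero-free half-plane for Dedekind zeta functions.
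\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field of degree $d\ge2$, with ring of integers $\O_F$, and
let $D$ be the absolute value of its discriminant. The group $K_2(F)$ is
generated by bimultiplicative symbols $\{a,b\}$, subject to $\{a,1-a\}=0$, and
$K_2(\O_F)$ is the common kernel of the tame symbols (see \cite{Weib}). Garland
\cite{Gar} proved that $K_2(\O_F)$ is finite. By analogy with the class number,
Soul\'e conjectured in \cite[\S5]{Soule03} that
\begin{equation}\label{eq:soule}
 \log|K_m(\O_F)_{\mathrm{tors}}|\le C(m,d)\log D .
\end{equation}

For $m=2$ and $F$ totally real, the Birch--Tate formula gives a bound of this
shape, at least for the odd part \cite{Wiles}. When $F$ has a complex place,
the available estimates come from the homology of arithmetic groups, and they
have a power of $D$ in place of $\log D$. For totally imaginary $F$ with $w_F$
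roots of unity, Emery \cite{Emery} obtained
\begin{equation}\label{eq:emery}
 \log\big|K_2(\O_F)\otimes\Z[\tfrac1{6w_F}]\big|\le C(d)\,D^2(\log D)^{d-1}.
\end{equation}
In this article we prove the case $m=2$ of \eqref{eq:soule} up to the exponent
of the logarithm, and we do so uniformly in the degree.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that every number field $F\ne\Q$
satisfies
\[
 \log|K_2(\O_F)|\le C(\log D)^C .
\]
\end{theorem}

The localization sequence, and the equality $H_2(\SL_n(\O_F),\Z)=K_2(\O_F)$ for
$n\ge5$ (see \cite{vdK}), give at once:

\begin{cor}
For every finite set $S$ of primes of $F$ and every $n\ge5$,
\begin{align*}
 \log|K_2(\O_F[S^{-1}])|&\le C(\log D)^C+\sum_{\p\in S}\log\N\p,\\
 \log|H_2(\SL_n(\O_F),\Z)|&\le C(\log D)^C.
\end{align*}
\end{cor}

Theorem \ref{thm:main} will be deduced from the following statement, whose only
hypothesis is that $F$ has many small primes.

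\begin{theorem}\label{thm:primes}
There is an absolute constant $C$ with the following property. Let
$Y\ge(d+\log D)^{10^6}$, and suppose that $F$ has at least $Y^{0.999}$ prime
ideals of norm at most $Y$. Then:
\begin{enumerate}
\item there is a set $S$ of at most $Y^C$ primes such that $K_2(\O_F)$ is
contained in the group generated by the symbols of $S$-units;
\item if $F$ has at least two archimedean places, $\log|K_2(\O_F)|\le Y^C$.
\end{enumerate}
\end{theorem}

To verify the hypothesis we quote the following result of Cureton and Thorner
\cite[Theorem 1.1]{CT}. It extends the method of \cite{OAI}, and Liu \cite{Liu}
has lowered the constant to less than $7/8$.

\begin{theorem}[Cureton--Thorner]\label{thm:qrh}
For every number field $F$, the function $\zeta_F(s)$ has no zero with
$\operatorname{Re}s>31/32$.
\end{theorem}

These three papers are recent preprints. We use Theorem \ref{thm:qrh} only in
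the final deduction of Theorem \ref{thm:main}, and Theorem \ref{thm:primes}
does not depend on it. For some families it is not needed at all. In a pure
cubic field, for instance, every rational prime $q\equiv2\bmod3$ has a factor of
norm $q$.

The proof has two parts. The first follows the method of Bass and Tate
\cite{BT}, which removes primes from a generating set one at a time.
Groenewegen \cite{Groen} carried this method down to primes of norm $4D^{3/2}$,
and Belabas and Gangl \cite{BG} turned it into an algorithm. We continue until
only $(\log D)^{O(1)}$ primes are left. The second part shows that Steinberg
relations of small height already define a finite group, whose order is then
bounded by a determinant.

Both parts require many solutions of $A_1+A_2=A_3$ with prime factors in a very
small set. Over $\Q$ such solutions were counted by Lagarias and Soundararajan
\cite{LS} under GRH, and by Harper \cite{Harper} unconditionally. Bourgain and
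Larsen \cite{BL} applied the circle method to this equation in cosets of
multiplicative subgroups. Over a varying field the small primes might be badly
distributed, notably with respect to Hecke characters of infinite order, about
which Theorem \ref{thm:qrh} says nothing. We repair this by multiplying with
subset products of a few random ideals, a device that goes back to Erd\H os and
R\'enyi \cite{ER}. The random ideals are constructed in \S\ref{sec:random}, the
solutions are counted in \S\S\ref{sec:count}--\ref{sec:major}, and the two parts
of the argument occupy \S\ref{sec:gen} and \S\ref{sec:rel}.

Bounds for all the groups $K_m(\O_F)$ were given by Soul\'e \cite{Soule03}, and
improved by Bayer-Fluckiger, Emery and Houriet \cite{BEH} and, for totally real
and CM fields, by de la Torre Dur\'an \cite{dlTD}. Like \eqref{eq:emery}, they
bound the logarithm of the order by a power of $D$ and omit some small primes.
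We do not treat $m>2$. Nor do we reach \eqref{eq:soule} itself for $m=2$: our
exponent $C$ is very large, and the number of our generators already exceeds
$\log D$.

\section{Notation and a lemma about heights}

From now on we assume the hypothesis of Theorem \ref{thm:primes} and put
$L=Y^{1/10^6}$, so that $d+\log D\le L$. We may suppose that $L$ is large, since
bounded $L$ leaves only finitely many fields. Implied constants are absolute,
and $o(1)$ refers to $L\to\infty$. We fix
\[
 \delta=\tfrac1{200},\qquad z=L^{20},\qquad k=\lfloor L^{300}\rfloor,\qquad
 E=\exp(L^{32}),\qquad Q=\exp(L^{36}).
\]
We write $a\lesssim b$ for $a\le\exp(O(L^{35}))\,b$. Thus $Y\lesssim1$ and
$E^d\lesssim1$, while a factor hidden in $\lesssim$ is $Q^{o(1)}$.

At most $dY^{0.998}$ primes have norm $\le Y^{0.998}$. By the pigeonhole
principle there are therefore $y\in[Y^{0.998},Y]$ and disjoint sets
$\Sigma_{i,j}$ ($1\le i\le3$, $1\le j\le2k$), each consisting of at least
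$3y^{1-\delta}$ primes with
\[
 y\le\N\p\le\min(Y,\,ye^{1/(2k)}).
\]
Let $\Sigma$ be their union. Note that $6k\le y^\delta$ and $\log y\le L$.

Write $\O=\O_F$ and $F_\infty=F\otimes\R$. For an archimedean place $\sigma$,
let $d_\sigma$ be the local degree and $|\cdot|_\sigma$ the ordinary absolute
value. On $F_\infty$ we put
\[
 \|x\|=\max_\sigma|x|_\sigma,\qquad \N(x)=\prod_\sigma|x|_\sigma^{d_\sigma},
 \qquad e(x)=\exp(2\pi i\operatorname{Tr}x),
\]
and we use the self-dual measure, for which $\O$ has covolume $\sqrt D$. We fix
a smooth function $\omega\colon\R\to[0,1]$, supported in $[-1,1]$ and equal to
$1$ on $[-\frac12,\frac12]$. The \emph{height} of an id\`ele $\xi$, in particular
of an element of $F^\times$, is
\[
 \sum_\sigma d_\sigma\big|\log|\xi|_\sigma\big|+\sum_\p|v_\p(\xi)|\log\N\p .
\]

We shall often use the following remark. A unit $u\ne1$ cannot satisfy
$\|u-1\|<1$, because $\N(u-1)\ge1$.

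\begin{lemma}\label{lem:heights}
Let $\Gamma\subset F^\times$ be a subgroup of rank $r\ge1$ that contains $r$
independent elements of height at most $y$. Then $\Gamma$ modulo torsion has a
basis in which all elements of height at most $y$ have coordinates bounded by
$\exp(O(r(L+\log r)))$.
\end{lemma}

\begin{proof}
An element $u$ of height less than $h_0=12^{-d}/10$ is a unit. By the pigeonhole
principle, some $u^j$ with $1\le j\le12^d$ has argument at most $\pi/6$ in
absolute value at every archimedean place. Then $\|u^j-1\|<1$, so $u^j=1$.

Thus $\Gamma$ modulo torsion is a lattice whose nonzero vectors have norm at
least $h_0$ for the height norm. It has a basis of vectors of norm at most $ry$
\cite[Ch.~V, Lemma 8]{Cassels}. A nonzero coordinate of an element $x$ of height
at most $y$ is, up to sign, the index of the sublattice obtained by substituting
$x$ for a basis vector. This index is at most the number of lattice points of
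norm $\le r^2y$, which is at most $(1+2r^2y/h_0)^r$.
\end{proof}

\section{Random ideals}\label{sec:random}

In this section $V\ge\exp(L^4)$ is a parameter. An ideal is \emph{rough} if it
has no prime factor of norm $\le\exp((\log V)^2)$. To a rough ideal $\fr$ we
attach an id\`ele $\br$ with divisor $\fr^{-1}$ and with component $1$ at the
places not dividing $\fr$. Its norm is $|\br|=\N\fr$.

A \emph{test function} is a function $\Theta$ on $\A_F^\times/F^\times$ such
that:
\begin{itemize}
\item $|\Theta|\le1$, and $\Theta$ is invariant under the finite unit id\`eles
$\equiv1\bmod\ff$, for some $\ff$ with $\N\ff\le V$;
\item $|\Theta(x\xi)-\Theta(\xi)|\le V^{1/4}\|x-1\|$ for $x\in F_\infty^\times$
with $\|x-1\|\le1$.
\end{itemize}
We denote by $\overline\Theta(s)$ its mean over the classes of norm $e^s$.

Our test functions will have the form
\begin{equation}\label{eq:theta}
 \Theta(\xi)=\sum_{\gamma\in F^\times}\Psi(\gamma\xi),
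\end{equation}
where $\Psi$ is supported on id\`eles with a given divisor and with archimedean
part in a set $X\cdot\{x:\|x-1\|\le\frac14\}$. By the remark before Lemma
\ref{lem:heights}, at most one term is nonzero. Unfolding shows that
$\overline\Theta(s)$ is $c_F^{-1}$ times the integral of $\Psi$ over the
id\`eles of norm $e^s$. Here $c_F$ is the volume of the group of id\`ele classes
of norm $1$. The class number formula and the usual bound for the residue of
$\zeta_F$ (see \cite{Lou}) give $c_F\le\exp(L^2)$.

\begin{lemma}\label{lem:ideal}
For each $p\ge(\log V)^6$ there is a random rough integral ideal $\fr$, said to
have \emph{parameter} $p$, such that:
\begin{enumerate}
\item $|\log\N\fr-p|\le1/V$;
\item $\Pb(\fd\mid\fr)\le\N\fd^{-1+\delta}$ for every integral ideal $\fd$;
\item $\Ex\,\Theta(\eta\br)=\overline\Theta(\log|\eta|+p)+O(1/V)$ for every
test function $\Theta$ and every id\`ele $\eta$.
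\end{enumerate}
\end{lemma}

\begin{proof}
Choose an id\`ele $\xi$ of norm $1$ whose class is Haar distributed. For an
integral ideal $\n$, the archimedean parts of the $\gamma\xi$ ($\gamma\in F$)
whose finite part is divisible by $\n$ form a lattice
$\Lambda_\n\subset F_\infty$ of covolume $\sqrt D\,\N\n$. Its nonzero vectors
satisfy $\|x\|\ge\N\n^{1/d}$. By Minkowski's second theorem it has a fundamental
domain of diameter at most $e^{L^2}\N\n^{1/d}$.

Let $\mathcal B=\{x:\|x-e^{p/d}\|\le e^{p/d}V^{-2}\}$. If $\N\n\le e^{p/2}$,
each coset of $\Lambda_\n$ thus has
$(1+O(V^{-10}))\vol(\mathcal B)/(\sqrt D\,\N\n)$ points in $\mathcal B$. The sum
of $1/\N\p$ over the primes of norm $\le\exp((\log V)^2)$ is at most
$\frac1{10}\log V$. We sieve out these primes by inclusion--exclusion, truncated
at $\lceil10\log V\rceil$ factors. By the Bonferroni inequalities, for
$\N\ff\le V$, each invertible class modulo $\ff$ contains
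\[
 (1+O(V^{-2}))\frac{\vol(\mathcal B)}{\sqrt D\,\varphi(\ff)}
 \prod_{\N\p\le\exp((\log V)^2)}\Big(1-\frac1{\N\p}\Big)
\]
id\`eles $\gamma\xi$ with rough integral divisor and archimedean part in
$\mathcal B$. In particular there are at least $e^pV^{-3d}$ such id\`eles in
all. Choose one uniformly, and let $\fr$ be its divisor.

The product formula gives (1). For (2) we may assume that $\fd\neq\O$ is rough
and that $\N\fd\le2e^p$. The points of $\Lambda_\fd$ are $\N\fd^{1/d}$-separated,
so $\mathcal B$ contains at most $e^{O(d)}e^p/\N\fd$ of them. Hence
$\Pb(\fd\mid\fr)\le V^{4d}/\N\fd$, and $V^{4d}\le\N\fd^\delta$ by roughness.

Finally, $\br\equiv\xi^{-1}xt$ modulo $F^\times$, where $x\in\mathcal B$ and $t$
is a finite unit id\`ele. Given $\xi$, the class of $t$ modulo $\ff$ is uniform
up to $O(V^{-2})$. Replacing $x$ by $e^{p/d}$, and $t$ by an independent uniform
unit id\`ele, gives (3).
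\end{proof}

A \emph{cube} is a family of independent random ideals $\fr_{j,a}$
($1\le j\le n$, $a\in\{0,1\}$) as in Lemma \ref{lem:ideal}, where
$V\le2^n$ and $n\le V^{1/4}$. For $\eps\in\{0,1\}^n$ we put
$\fr_\eps=\prod_j\fr_{j,\eps_j}$, and we let $p_\eps$ be the sum of the
parameters of these factors.

\begin{lemma}\label{lem:cube}
For every test function $\Theta$, id\`ele $\eta$ and weights $|h(\eps)|\le1$,
\[
 \Ex\,\Big|2^{-n}\sum_\eps h(\eps)\Big(\Theta(\eta\br_\eps)
 -\overline\Theta(\log|\eta|+p_\eps)\Big)\Big|^2\ll\frac1V .
\]
\end{lemma}

\begin{proof}
Expand the square. The diagonal contributes $O(2^{-n})$. If
$\eps_j\ne\eps'_j$, condition on all the ideals except $\fr_{j,0}$ and
$\fr_{j,1}$. The terms of index $\eps$ and $\eps'$ are then independent. By
Lemma \ref{lem:ideal} each has mean $O(nV^{-3/4})=O(V^{-1/2})$.
\end{proof}

\begin{lemma}\label{lem:cover}
There is a set $S_*$ of at most $L^{29}$ primes, with norms in the interval
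$(4D^{3/2},\exp(L^{29})]$, that has the following property. For every prime $v$
with $\N v\le4D^{3/2}$ and every id\`ele $\xi$ of norm $1$, there is
$\gamma\in F^\times$ such that $\gamma\xi$ is $\equiv1\bmod v$, has divisor
supported in $S_*$, and has height at most $L^{29}$.
\end{lemma}

\begin{proof}
Take $V=\exp(L^4)$ and a cube with $n=\lceil2L^4\rceil$ and all parameters equal
to $L^{24}$. In \eqref{eq:theta}, let $\Psi(\xi)=\prod_\sigma\omega(4|\xi-1|_\sigma)$
if the finite part of $\xi$ is a unit $\equiv1\bmod v$, and $\Psi(\xi)=0$
otherwise. Then $\overline\Theta(0)\ge\exp(-L^3)$.

Call a class $\eta$ with $\log|\eta|=-nL^{24}$ \emph{covered} if
$\Theta(\eta\br_\eps)\ne0$ for some $\eps$. By Lemma \ref{lem:cube}, the expected
proportion of classes that are not covered is at most $V^{-1/2}$. There are at
most $e^{3L}$ primes $v$. So we can fix a cube for which, for every $v$, more
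than half of the classes are covered. The class of $\xi$ is then a quotient of
two covered classes. Hence some $\gamma\xi$ is $\equiv1\bmod v$, has divisor
$\fr_\eps/\fr_{\eps'}$, and has archimedean absolute values in $[\frac12,2]$.
Take for $S_*$ the set of prime factors of the $\fr_{j,a}$.
\end{proof}

\section{Solutions of $A_1+A_2=A_3$}\label{sec:count}

For the rest of the article we take
\[
 V=\exp(L^{38}),\qquad p=(\log V)^6,\qquad n=3\lceil2\log V\rceil,\qquad
 H^d=y^{3k/2}e^{(n+1)p}.
\]
Let $w_1,\dots,w_n$ be the numbers $8L\cdot2^{-i}$, $L\cdot2^{-i}$ and again
$L\cdot2^{-i}$, for $1\le i\le n/3$. In our cubes, $\fr_{j,a}$ has parameter
$p+aw_j$.

A \emph{batch} consists of three cubes and three \emph{spare} ideals of
parameter $p$. We take $\lceil2Y^3\rceil$ batches, with all the ideals
independent. These ideals are the \emph{atoms}. There are at most $Y^4$ of them,
and we distinguish them by their labels. The parameter of an atom $\g$ is
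written $p(\g)$.

\subsection*{Settings}
A \emph{datum} consists of a finite set $T$ of primes, containing all those of
norm $\le z$, and of three elements
\[
 X_1,\ X_2,\ X_3=X_1+X_2\quad\text{in}\quad
 F_\infty^\times\times\prod_{\p\in T}(\O_\p\smallsetminus\{0\}).
\]
Let $\ft_i$ be the divisor of $X_i$, and $\m=\ft_3\prod_{\p\in T}\p$. We require
\[
 \N\ft_i\le E,\qquad\N\m\le E,\qquad H/E\le|X_i|_\sigma\le HE .
\]
We also require the archimedean parts of $X_1$ and $X_2$ to lie in a fixed grid
of mesh $H\exp(-L^{34})$. Their finite parts will matter only modulo $1+\m$, so
there are $\lesssim1$ data.

A \emph{setting} consists of a datum, a batch, three distinct atoms
$\g_1,\g_2,\g_3$ not belonging to the cubes of that batch, and integers $k_i$
such that
\begin{equation}\label{eq:si}
 s_i:=\log\N(X_{i,\infty})-\log\N\ft_i-k_i\log y-p(\g_i)-np\ \in[3L,7L].
\end{equation}
We can always choose $k_i$ so that $s_i\in[4L,5L]$. In any case
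$k_i=3k/2+O(L^{33})$. There are $\lesssim1$ settings.

Fix a setting. Put $r_1=r_2=E^{-4}$ and $r_3=E^{-1}$. For $A\in F^\times$ let
\[
 \Phi_i(A)=\N(A/X_{i,\infty})\prod_\sigma\omega\big(|A/X_i-1|_\sigma/r_i\big),
\]
provided that $A$ satisfies the following congruence at the primes of $T$, and
$\Phi_i(A)=0$ otherwise:
\begin{equation}\label{eq:cong}
 A\in X_i(1+\m)\quad(i=1,2),\qquad A\in X_3+\m\quad(i=3).
\end{equation}
If all the $\Phi_i(A_i)$ are nonzero, then $A_1+A_2\in X_3+\m$ and
\begin{equation}\label{eq:plateau}
 |A_1+A_2-X_3|_\sigma\le\tfrac14r_3|X_3|_\sigma .
\end{equation}

Let $\fs=\p_1\cdots\p_{k_i}$, where the $\p_j$ are independent and uniform in
$\Sigma_{i,j}\smallsetminus T$. Each of these sets has at least $2y^{1-\delta}$
elements. So $\p_j$ also has property (2) of Lemma \ref{lem:ideal}. Using the
$i$-th cube of the batch, we define a measure $\mu_i$ on the triples
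$(\eps,\fs,A)$ such that $A$ generates the ideal $\ft_i\g_i\fr_\eps\fs$. Such a
triple has mass
\[
 Z_i^{-1}\,2^{-n}\,\Pb(\fs)\,\Phi_i(A),
\]
where the constant $Z_i$ is specified below. There is at most one $A$ of
positive mass for each $(\eps,\fs)$. A function of the triple is \emph{simple}
if it is $1$, or the indicator of an event $\eps_j=a$ or $\p_j=\p$.

\subsection*{The model}
Consider the sum of three independent uniform variables on $[0,8L]$, $[0,L]$ and
$[0,L]$. Its density is $1/(8L)$ on $[2L,8L]$. Truncating the three binary
expansions gives $\sum\eps_jw_j$, with an error at most $1/V$. Let $\pi_j(s)$ be
the probability that $\eps_j=1$, given that the sum is $s$. Fixing one digit
leaves two of the variables uniform, so $\pi_j$ is $O(1)$-Lipschitz on
$[2L,8L]$.

Let $\bar\mu_i$ be the probability law described as follows.
\begin{itemize}
\item The ideal $\fs$ has the law above. Given $\fs$, the finite part of $A$ is
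uniform among the finite id\`eles with divisor $\ft_i\fs$ satisfying
\eqref{eq:cong}.
\item The archimedean part $A_\infty$ is independent of these, with density
proportional to $\prod_\sigma\omega(|A/X_i-1|_\sigma/r_i)$.
\item Given all this, $\eps_j=1$ with probability
$\pi_j\big(\log\N(A_\infty)-\log\N(\ft_i\fs)-p(\g_i)-np\big)$.
\end{itemize}
We shall use only one digit $\eps_j$ at a time. By \eqref{eq:si}, the argument
of $\pi_j$ lies in $[2L,8L]$.

\begin{lemma}\label{lem:model}
There is a constant $Z_i$, with $Z_i^{-1}\lesssim1$ and depending only on $F$,
$L$, $i$ and the congruence subgroup in \eqref{eq:cong}, such that the following
holds. Let $h$ be simple. Let $\Psi(A)$ be a function of $A_\infty$ and of $A$
modulo $\q\m$, where $\N\q\le Q^2$, which is bounded by $1$ and is
$Q^2/H$-Lipschitz in $A_\infty$. Then
\[
 \Ex\,|\mu_i(h\Psi)-\bar\mu_i(h\Psi)|\le V^{-1/3},
\]
even if we condition on all the atoms outside the $i$-th cube.
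\end{lemma}

\begin{proof}
Fix $\fs$ and $\g_i$. The sum of $\frac12\Phi_i\Psi$ over the generators of
$\ft_i\g_i\fr_\eps\fs$ is $\Theta(\mathbf g_i\br_\eps)$, where $\Theta$ is a test
function of the form \eqref{eq:theta} with divisor $\ft_i\fs$ and $\ff=\q\m$.
Apply Lemma \ref{lem:cube}, and then replace $\sum\eps_jw_j$ by the continuous
sum. Unfolding gives the finite part of the model. At infinity we get the
multiplicative Haar measure, times the constant density $1/(8L)$, times $\pi_j$
or $1-\pi_j$ if $h$ involves $\eps_j$. The factor $\N(A/X_{i,\infty})$ in
$\Phi_i$ converts this Haar measure into the additive one.

The main term is therefore $Z_i\,\bar\mu_i(h\Psi)$. Here $Z_i$ is the product of
$(8Lc_F)^{-1}$, the proportion of id\`eles with divisor $\ft_i\fs$ that satisfy
\eqref{eq:cong}, and the Haar integral of the archimedean weight. So
$Z_i\ge E^{-O(d)}$. The error has expectation $\lesssim V^{-1/2}$.
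\end{proof}

Let $\varrho$ be the maximum of the density of $A_\infty$ under $\bar\mu_3$. Then
$\varrho^{-1}\lesssim H^d$. For a function $h$ of three triples we define the
normalized count
\[
 \langle h\rangle=\frac1{\sqrt D\,\N\m\,\varrho}
 \int_{A_1+A_2=A_3}h\;d\mu_1\,d\mu_2\,d\mu_3 .
\]
By a character of $F^\times$ we mean any homomorphism to the unit circle.

\begin{prop}\label{prop:count}
The atoms can be chosen so that $\mu_i(1)=1+o(1)$ in all settings, and so that
the following holds.
\begin{enumerate}
\item For every character $\chi$ of $F^\times$ there is a batch such that
\begin{equation}\label{eq:twisted}
 \langle\chi(A_1)\bar\chi(A_2)\rangle=\mu_1(\chi)\,\mu_2(\bar\chi)+o(1)
\end{equation}
in all the settings that use this batch and its spare ideals. If $\chi$ is
trivial on the $\Sigma$-units, then \eqref{eq:twisted} holds in all settings.
\item In every setting there is $\mathfrak S=1+o(1)$ such that, for all simple
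functions $h_i$ of the $i$-th triple,
\[
 \langle h_1h_2h_3\rangle=\big(\mathfrak S+O(k/y)\big)
 \prod_i\bar\mu_i(h_i)+O(E^{-1/2}).
\]
\end{enumerate}
\end{prop}

The proof takes up the next two sections.

\section{Minor arcs}\label{sec:minor}

Fix a setting. Let $\m^\vee$ be the dual of $\m$ for the trace form, and give
$F_\infty/\m^\vee$ its Haar probability measure. For $\lambda\in F$ and
$\beta\in F_\infty$ put
\[
 \q(\lambda)=\{x\in\O:x\lambda\in\m^\vee\},\qquad
 a(\beta)=\prod_\sigma\max(1,H|\beta|_\sigma)^{d_\sigma}.
\]
The \emph{level} of $\theta\in F_\infty/\m^\vee$ is
$\ell(\theta)=\min_{\lambda\in F}\N\q(\lambda)\,a(\theta-\lambda)$. By
Minkowski's theorem there are $q\in\O\smallsetminus\{0\}$ and $b\in\m^\vee$ with
$\|q\|\le H^{1/2}$ and $\|q\theta-b\|\le H^{-1/2}$. Taking $\lambda=b/q$ shows
that $\ell(\theta)\le H^{d/2}$.

Let $f_i(\fr,\fs,A)$ be functions bounded by $1$, fixed before the atoms are
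chosen. We suppose that $f_3$ is $1$ or the indicator of an event $\p_j=\p$. Put
\begin{gather*}
 \mathcal S_i(\fr,\theta)=\sum_\fs\Pb(\fs)\sum_{(A)=\ft_i\fr\fs}
 \Phi_i(A)f_i(\fr,\fs,A)\,e(\theta A),\\
 \mathcal M(f_1,f_2,f_3)=H^d\int_{\ell(\theta)>Q}\ \prod_{i=1}^3
 \Big(2^{-n}\sum_\eps|\mathcal S_i(\g_i\fr_\eps,\theta)|\Big)\,d\theta .
\end{gather*}
The elements $A$ in $\mathcal S_i$ lie in one coset of $\m$, so
$|\mathcal S_i|$ is well defined modulo $\m^\vee$.

\begin{lemma}\label{lem:minor}
We have $\Ex\,\mathcal M(f_1,f_2,f_3)\le Q^{-1/12}$.
\end{lemma}

\begin{proof}
Fix $\eps$ in each cube, and let
$G_i(\theta)=\Ex\,|\mathcal S_i(\g_i\fr_\eps,\theta)|$. The three ideals
$\g_i\fr_\eps$ are independent, so we have to bound $\int G_1G_2G_3$. Let
$Q\le R\le H^{d/2}$. Let $\mathcal A$ be the set of $\theta$, in a fundamental
domain for $\m^\vee$, with $R<\ell(\theta)\le2R$. For $\theta\in\mathcal A$ we
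write $\theta=\lambda+\beta$ and $\q=\q(\lambda)$, with
$\N\q\,a(\beta)=\ell(\theta)$. We shall prove that
\begin{equation}\label{eq:two}
 \int_{\mathcal A}G_i^2\lesssim R^{6\delta}H^{-d},\qquad
 \sup_{\mathcal A}G_3\lesssim R^{-1/8+\delta}.
\end{equation}
The lemma follows by Cauchy--Schwarz and summation over dyadic $R$, since
$1/8-7\delta>1/12$.

\smallskip
\emph{Common factors.} Let $\fb$ be the product of $\ft_i\g_i\fr_\eps$ and some
of the $\p_j$, and let $\fd=\gcd(\q,\fb)$. The ideal $\fb/\ft_i$ has at most $3k$
prime factors, all of norm at least $y$. It is a product of at most $3k$
independent random ideals with property (2) of Lemma \ref{lem:ideal}.

An ideal of norm $\le2R$ has at most $\nu=\log(2R)/\log y$ prime factors of norm
$\ge y$, and $(6k)^\nu\le(2R)^\delta$. So $\q$ has at most $2^\nu$ divisors
$\mathfrak e$ composed of such primes, and each of them divides $\fb/\ft_i$ with
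probability at most $(3k)^\nu\N\mathfrak e^{-1+\delta}$. Consequently
\begin{equation}\label{eq:gcd}
 \Ex\,\N\fd\lesssim R^{2\delta},\qquad
 \#\{\text{divisors of $\fb$ of norm}\le2R\}\lesssim R^\delta .
\end{equation}

\smallskip
\emph{Factorization.} Let $I$ be a set of indices, $M=y^{|I|}$ and
$\fs_I=\prod_{j\in I}\p_j$. For each value of $\fs_I$, Minkowski's theorem gives
a nonzero $s\in\fs_I$ with $\|s\|^d\le\sqrt D\,\N\fs_I$. Then $(s)=\fs_I\n$ with
$\N\n\le\sqrt D$, and each $|s|_\sigma$ is within a factor $3D$ of $M^{1/d}$.
There are $\lesssim1$ possible ideals $\n$, and given $\n$ the element $s$
determines $\fs_I$.

Let $\fb=\ft_i\g_i\fr_\eps\fs/\fs_I$. An element $A$ with $\Phi_i(A)\ne0$ can be
written $A=sm$, where $m$ generates $\fb\n^{-1}$ and each $|m|_\sigma$ is within
a factor $E^2$ of $HM^{-1/d}$. Given $\fb$ and $\n$, there are $\lesssim1$ such
elements $m$. Indeed this region is covered by $\lesssim1$ small multiplicative
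boxes, and each box contains at most one generator.

\smallskip
\emph{The mean square.} Suppose first that $R^3>y^k$. Parseval's identity gives
\[
 \int|\mathcal S_i|^2\le4y^{-k_i(1-\delta)}\le4y^{2\delta k}H^{-d}
 \le4R^{6\delta}H^{-d}.
\]
Otherwise choose $I$ with $R^3\le M\le yR^3$. Then
$G_i(\theta)\le\Ex_\fb\sum_{\n,m}|P(m\theta)|$, where
$P(\theta')=\sum_{s\in\O}\alpha(s)e(\theta's)$ depends on $\fb,\n,m$ and
satisfies $\sum|\alpha(s)|^2\le4M^{-1+\delta}$.

Fix $\fb,\n,m$, and a divisor $\fd$ of $\fb$. We claim that
$\theta\mapsto m\theta\bmod\O^\vee$ is at most $\N\fd$-to-one on the part of
$\mathcal A$ where $\gcd(\q,\fb)=\fd$. Suppose that $\theta_1$ and $\theta_2$
have the same image. Then $\theta_1-\theta_2\in\fb^{-1}\m^\vee$, and so
$\beta_1-\beta_2\in(\q_1\q_2\fb)^{-1}\m^\vee$. If $\beta_1\ne\beta_2$, this gives
\[
 \frac{M}{H^d\,\N\q_1\N\q_2}\lesssim\N(\beta_1-\beta_2)
 \le\frac{2^da(\beta_1)a(\beta_2)}{H^d}.
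\]
Hence $M\lesssim R^2$, which is false. So
$\theta_1-\theta_2=\lambda_1-\lambda_2$. Modulo $\m^\vee$ this element is killed
by $\fb$ and by $\operatorname{lcm}(\q_1,\q_2)$, hence by $\fd$. This proves the
claim.

By the claim and Parseval's identity, the integral of $|P(m\theta)|^2$ over that
part of $\mathcal A$ is
\[
 \lesssim\N\fd\cdot\N(m)^{-1}M^{-1+\delta}\lesssim\N\fd\cdot R^{3\delta}H^{-d}.
\]
By Cauchy--Schwarz,
$G_i^2\lesssim(\Ex\,\N\fd)\;\Ex_\fb\sum_{\n,m}|P(m\theta)|^2/\N\fd$. We
integrate and use both parts of \eqref{eq:gcd}, and obtain the first bound in
\eqref{eq:two}.

\smallskip
\emph{The pointwise bound.} Choose disjoint sets $I,I'$ such that $M$ and $M'$
are within a factor $y$ of $R^{5/4}$ and $R^{1/4}$. This is possible because
$R^{3/2}\le H^{3d/4}$. Factor as above with respect to both sets, so that
$A=stm$ and $(m)=\fb(\n\n')^{-1}$. By \eqref{eq:gcd}, the ideals $\fb$ with
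$\N\fd>R^{1/2}$ contribute $\lesssim R^{-1/2+2\delta}$ to $G_3$. Fix one of the
other $\fb$, and fix $\n,\n',m$.

We separate the variables in $\Phi_3(stm)$, by Mellin inversion at each
archimedean place and by splitting $s$ and $t$ into classes modulo $\m\n\n'$.
This costs a factor $\lesssim1$. It remains to bound a sum
\[
 \mathcal B=\sum_{s,t\in\O}\alpha(s)\alpha'(t)e(m\theta st),\qquad
 \sum|\alpha|^2\le M^{-1+\delta},\quad\sum|\alpha'|^2\le M'^{-1+\delta}.
\]
Choose $W\ge0$ on $F_\infty$ with $W\ge1$ on the range of $s$, with
$\int W\lesssim M$, and with Fourier transform supported in $\|\xi\|\le M^{-1/d}$.
Then
\[
 |\mathcal B|^2\le M^{-1+\delta}\sum_{t,t'}\alpha'(t)\overline{\alpha'(t')}
 \sum_{s\in\O}W(s)e(m\theta(t-t')s).
\]
Let $\tau=t-t'\ne0$. By Poisson summation the inner sum vanishes unless
$m\theta\tau=b+\xi$ with $b\in\O^\vee$ and $\|\xi\|\le M^{-1/d}$.

Suppose that this happens. The element $m\lambda\tau-b=\xi-m\beta\tau$ has norm
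$\lesssim a(\beta)/M$. It lies in $(\n\n'\q)^{-1}\m^\vee$, whose nonzero elements
have norm $\gtrsim1/\N\q$. As $a(\beta)\N\q\le2R$, it is zero. The equation
$m\lambda\tau=b$ shows that $\q$ divides $\tau\fb$, so $\N\q\le\N\fd\,\N(\tau)$.
The equation $m\beta\tau=\xi$, with the bound for $\|\tau\|$, gives
$a(\beta)\N(\tau)\lesssim M'$. Therefore $R\lesssim M'\N\fd\lesssim R^{3/4}$, a
contradiction.

Only the terms $t=t'$ remain. Thus
$|\mathcal B|^2\lesssim M^\delta M'^{-1+\delta}\lesssim R^{-1/4+2\delta}$, which
gives the second bound in \eqref{eq:two}.
\end{proof}

\section{Major arcs}\label{sec:major}

We now prove Proposition \ref{prop:count}. Write the condition
$x:=A_1+A_2-A_3=0$ as $\int e(\theta x)\,d\theta$. Let
$\omega_Q(\beta)=\prod_\sigma\omega(H|\beta|_\sigma/2Q)$. For $\N\q(\lambda)\le Q$
the functions $\omega_Q(\theta-\lambda)$ have disjoint supports, because
$H^d>Q^{d+3}$. Their sum is $1$ wherever $\ell(\theta)\le Q$. Hence
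$\langle h\rangle$ is the sum of
\begin{equation}\label{eq:major}
 \varrho^{-1}\int h\;\kappa(x)\sum_{\N\q\le Q}c_\q(x)\;d\mu_1\,d\mu_2\,d\mu_3
\end{equation}
and of an integral over $\ell(\theta)>Q$, which we call the minor part. Here
\[
 \kappa(x)=\int_{F_\infty}\omega_Q(\beta)e(\beta x)\,d\beta,\qquad
 c_\q(x)=\sum_{\lambda\in F/\m^\vee,\ \q(\lambda)=\q}e(\lambda x).
\]
We have $\int\kappa=1$ and $\int|\kappa|\le e^{O(d)}$, and $\kappa$ decays rapidly
beyond $\|x\|=H/Q$. The function $c_\q$ depends only on $x\in\m$ modulo $\q\m$.

\subsection*{Replacing the measures}
There are $\lesssim Q^2$ ideals $\q$. For each of them,
$Q^{-d-2}\varrho^{-1}\kappa c_\q$ satisfies the hypotheses of Lemma
\ref{lem:model} as a function of any one of the $A_i$. As $Q^{d+10}=V^{o(1)}$,
Markov's inequality and a union bound show that the following holds in all
settings, with probability $1-o(1)$.
\begin{itemize}
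\item If $h=h_1h_2h_3$ with $h_i$ simple, replacing the three $\mu_i$ by
$\bar\mu_i$ changes \eqref{eq:major} by at most $V^{-1/8}$.
\item If $h$ is any function of the first two triples with $|h|\le1$, replacing
$\mu_3$ by $\bar\mu_3$ changes \eqref{eq:major} by at most $V^{-1/8}$.
\item $|\mu_i(\psi)-\bar\mu_i(\psi)|\le V^{-1/8}$ for all additive characters
$\psi$ of $\O$ with conductor of norm at most $Q^2$. In particular
$\mu_i(1)=1+o(1)$.
\end{itemize}
In the second item, the error is bounded by the integral against
$\mu_1\times\mu_2$ of the absolute error in the variable $A_3$, and this bound
does not depend on $h$.

Under $\bar\mu_3$, the components of $A_3$ at $T$ are uniform in $X_3+\m$. So only
the $\q$ prime to $T$ contribute. For these, $c_\q$ is the sum of the additive
characters $\psi$ of $\O$ of conductor $\q_\psi=\q$. By \eqref{eq:plateau}, the
density of $A_3$ at infinity equals $\varrho$ within distance $H/(4E^2)$ of
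$A_1+A_2$. Therefore
\begin{equation}\label{eq:arch}
 \varrho^{-1}\int\kappa(A_1+A_2-A_3)\,d\bar\mu_3=1+O(Q^{-10}).
\end{equation}
Given $\fs$, the mean of $\psi(A)$ under $\bar\mu_i$ is a product over the prime
powers $\p^j$ exactly dividing $\q_\psi$. The factor at $\p$ is
\begin{equation}\label{eq:local}
 1\ \text{ if }j\le v_\p(\fs),\qquad
 -\frac1{\N\p-1}\ \text{ if }j=v_\p(\fs)+1,\qquad0\ \text{ otherwise.}
\end{equation}

\subsection*{Simple functions}
Condition on the three ideals $\fs$. They are squarefree and pairwise coprime.
By \eqref{eq:local}, the mean of $c_\q(x)$ is multiplicative in $\q$ and vanishes
unless $\q$ is squarefree. At a prime $\p$ it equals $(\N\p-1)^{-1}$ if $\p$
divides one of the three ideals, and $-(\N\p-1)^{-2}$ otherwise. There are at most
$6k$ primes of the first kind, all of norm $\ge y$. So the sum over $\q$ is
$\mathfrak S+O(k/y)$, where
\[
 \mathfrak S=\sum_{\N\q\le Q,\ \q\text{ prime to }T}
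 \frac{\mu(\q)}{\varphi(\q)^2}=1+O(d/z).
\]
Still conditionally, each $\pi_j$ varies by $O(d/E)$ as $A_\infty$ varies. With
\eqref{eq:arch}, it follows that \eqref{eq:major} is equal to the right side in
Proposition \ref{prop:count}(2).

\subsection*{Arbitrary functions}
Let $h=f_1f_2$, where $f_i$ is a function of the $i$-th triple bounded by $1$. By
\eqref{eq:arch}, the expression \eqref{eq:major} equals
\begin{equation}\label{eq:psi}
 \sum_\psi\bar\mu_3(\bar\psi)\,\mu_1(f_1\psi)\,\mu_2(f_2\psi)+o(1),
\end{equation}
where $\q_\psi$ is prime to $T$ and has norm at most $Q$. For any $\psi$ with
$\q_\psi$ prime to $T$, \eqref{eq:local} gives
\begin{equation}\label{eq:decay}
 |\bar\mu_i(\psi)|\le\N\q_\psi^{-1+\delta}\;\Ex\,\N\gcd(\q_\psi,\fs)
 \le\N\q_\psi^{-1+3\delta}\le\N\q_\psi^{-0.98}.
\end{equation}

We claim that the matrix with entries
$(\N\q_\psi\N\q_{\psi'})^{-3/8}\,\bar\mu_i(\psi\bar\psi')$ has norm at most $2$.
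By \eqref{eq:decay} and Schur's test with the vector $\N\q_\psi^{-3/4}$, it is
enough to check that
\[
 \N\q_\psi^{3/8}\sum_{\psi'}\N\q_{\psi'}^{-9/8}\,\N\q_{\psi\bar\psi'}^{-0.98}\le2 .
\]
Extend the sum to all conductors prime to $T$. It becomes a product over
$\p\notin T$. Let $q=\N\p$ and $j=v_\p(\q_\psi)$. For $j=0$ the factor is
$1+O(q^{-1.1})$. For $j\ge1$ we distinguish whether $v_\p(\q_{\psi'})$ is less
than, equal to or greater than $j$, and find that the factor is at most
\[
 q^{3j/8}\Big(q^{-0.98j}\sum_{l<j}q^{-l/8}+q^{-9j/8}\sum_{l\le j}q^{0.02l}
 +\sum_{l>j}q^{-1.1l}\Big)\le1 .
\]
Since $\sum_{\N\p>z}\N\p^{-1.1}\ll dz^{-0.1}=o(1)$, the claim follows.

The same matrix formed with $\mu_i$ then has norm at most $3$. It is the Gram
matrix of the functions $\N\q_\psi^{-3/8}\psi$ in $L^2(\mu_i)$, so
\[
 \sum_\psi\N\q_\psi^{-3/4}|\mu_i(f_i\psi)|^2\le3\mu_i(1)\le4 .
\]
By \eqref{eq:decay}, the terms $\psi\ne1$ of \eqref{eq:psi} contribute
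$O(z^{-0.23})$. So \eqref{eq:major} equals $\mu_1(f_1)\mu_2(f_2)+o(1)$, uniformly
in $f_1$ and $f_2$.

\subsection*{The choice of the atoms}
It remains to control the minor parts. By Lemma \ref{lem:minor}, with probability
$1-o(1)$ we have $\mathcal M(f_1,f_2,f_3)\le Q^{-1/24}$ in all settings and for
all simple $f_i$ that do not involve $\eps$. In the definition of $\mathcal M$ the
absolute values are inside the sums over $\eps$. So the minor part is
$\lesssim Q^{-1/24}$ for all simple $h_i$. This proves assertion (2).

Now let $\chi$ be a character of $F^\times$. For each $\fr$, fix one element
$A_\fr$ among those occurring in $\mathcal S_i(\fr,\theta)$, if there is any.
Every quotient $A/A_\fr$ belongs to the set $\mathcal Y$ of $\Sigma$-units of
height at most $y$. Put $f_\chi(\fr,\fs,A)=\chi(A/A_\fr)$. The factor
$\chi(A_\fr)$ disappears in absolute values, so the minor part of
$\langle\chi(A_1)\bar\chi(A_2)\rangle$ is
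$\lesssim\mathcal M(f_\chi,f_{\bar\chi},1)$. This proves the last statement in
(1).

The group generated by $\mathcal Y$ has rank at most $2dY$. By Lemma
\ref{lem:heights}, there is a set of at most $\exp(Y^3)$ characters $\chi_0$ such
that every $\chi$ is uniformly within $H^{-2d}$ of some $\chi_0$ on $\mathcal Y$.
Replacing $\chi$ by $\chi_0$ changes $\mathcal M$ by $O(H^{-d})$.

Call a batch \emph{good} for $\chi_0$ if
$\mathcal M(f_{\chi_0},f_{\bar\chi_0},1)\le Q^{-1/24}$ in all the settings that
use this batch and its spare ideals. By Lemma \ref{lem:minor} this has
probability at least $1/2$, and the batches are independent. The probability that
some $\chi_0$ has no good batch is at most $\exp(Y^3)\,2^{-2Y^3}=o(1)$. This
completes the proof of Proposition \ref{prop:count}. \qed

\section{Generators for $K_2$}\label{sec:gen}

We fix atoms as in Proposition \ref{prop:count}. Let $S_0$ consist of the primes
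of norm at most $Y$ and of the set $S_*$ of Lemma \ref{lem:cover}. Let $S_1$ be
obtained by adding all the primes of norm at most $4D^{3/2}$. No prime of $S_1$
divides an atom.

For $S_0\subset S\subset S_1$, let $U(S)$ be the group of $x\in F^\times$ whose
divisor lies in the group generated by $S$ and by the quotients of two atoms. It
contains the group $U_S$ of $S$-units. Let $K(S)\subset K_2(F)$ be generated by
the symbols $\{a,b\}$ with $a,b\in U(S)$.

\begin{lemma}\label{lem:kernel}
Let $v\in S_1\smallsetminus S$. The kernel of $U(S)\to(\O/v)^\times$ is equal to
the group $U^1$ generated by the $u\in U(S)$ for which $1-u$ lies in
$U(S\cup\{v\})$ and has valuation $1$ at $v$.
\end{lemma}

\begin{proof}
Clearly $U^1$ is contained in the kernel. Call an element $u$ of the kernel
\emph{short} if its divisor is $\fu$ or $\fu\g/\g'$, where $\g,\g'$ are atoms,
$\fu$ is supported in $S$, and
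\[
 \sum_\p|v_\p(\fu)|\log\N\p+\sum_\sigma d_\sigma\big|\log|u|_\sigma\big|\le L^{30}.
\]

We first show that the short elements generate the kernel. Write an element $u$
of the kernel as a product $\xi_1\cdots\xi_m$ of id\`eles of norm $1$ that are
$\equiv1\bmod v$. We can arrange that the divisor of each $\xi_j^{\pm1}$ is
trivial, a prime of $S$, or a quotient of two atoms, and that its archimedean
part has height at most $L^{29}$. For $0<j<m$ apply Lemma \ref{lem:cover} to
$\xi_1\cdots\xi_j$, obtaining $\gamma_j$. Put $\gamma_0=1$ and $\gamma_m=u^{-1}$.
The quotients $\gamma_{j-1}/\gamma_j$ are short, and their product is $u$. If
$u\in U_S$, no atoms are needed.

Let $u$ be short and let $\chi$ be a character of $F^\times$ trivial on $U^1$.
Suppose that $u\in U_S$, or that $\chi$ is trivial on $U_S$. We shall prove that
\begin{equation}\label{eq:chiu}
 \chi(u)=1+o(1).
\end{equation}
Let $T$ consist of $v$, the primes of norm $\le z$ and the primes of $\fu$. We
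choose a datum as follows.
\begin{itemize}
\item At $\p\in T\smallsetminus\{v\}$, take $X_2=1$ and $X_1$ of valuation
$1+|v_\p(u)|$.
\item At $v$, take $X_1=1$ and $X_2\equiv-1$ such that $1+X_2$ and $u+X_2$ both
have valuation $1$. This is possible because $\N v>2$.
\item At infinity, take $X_1=HE^{-1/2}$ and $X_2=H$, rounded to the grid.
\end{itemize}
A second datum is obtained by replacing $X_1$ with $uX_1$, rounded to the grid.
The ideal $\m$ is the same for both.

If $u\in U_S$, we use the batch that Proposition \ref{prop:count}(1) attaches to
$\chi$, with its spare ideals. Otherwise we use a batch containing neither $\g$
nor $\g'$, with its spare ideals as $\g_2$ and $\g_3$; we take $\g_1=\g'$ for the
first datum and $\g_1=\g$ for the second. By the product formula we can use the
same $k_1$ for both. In either case \eqref{eq:twisted} holds in the two settings,
for $\chi$ and for the trivial character. The measure $\mu_2$ is common to the two
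settings. Multiplication by $u$ carries the first measure $\mu_1$ to the second,
$\mu_1'$, up to a rounding error of total mass at most
$E^{O(d)}\exp(-L^{34})=o(1)$. Hence $\mu_1'(\chi)=\chi(u)\mu_1(\chi)+o(1)$.

Consider a solution $A_1+A_2=A_3$ in either setting. Each $A_i$ involves $n+1$
atoms. So $-A_1/A_2$ lies in $U(S)$, while $1+A_1/A_2=A_3/A_2$ lies in
$U(S\cup\{v\})$ and has valuation $1$ at $v$. Thus $-A_1/A_2\in U^1$, and
$\chi(A_1)\bar\chi(A_2)=\chi(-1)$. Since $\langle1\rangle=1+o(1)$,
\eqref{eq:twisted} gives
\[
 \mu_1(\chi)\mu_2(\bar\chi)=\chi(-1)+o(1),\qquad
 \mu_1'(\chi)\mu_2(\bar\chi)=\chi(-1)+o(1).
\]
This proves \eqref{eq:chiu}. The estimate applies to all powers of $\chi$, and the
circle has no nontrivial subgroup close to $1$. So in fact $\chi(u)=1$.

Now let $\chi$ be any character trivial on $U^1$. By the case $u\in U_S$, its
restriction to $U_S$ comes from a character of $(\O/v)^\times$. Pull the latter
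back to $U(S)$, and extend it to a character $\chi_v$ of $F^\times$. Then
$\chi/\chi_v$ is trivial on $U^1$ and on $U_S$. By the second case, it is trivial
on all short elements. So $\chi$ is trivial on the kernel, and the lemma follows
by duality.
\end{proof}

\begin{prop}\label{prop:gen}
We have $K_2(\O_F)\subset K(S_0)$.
\end{prop}

\begin{proof}
Groenewegen \cite{Groen} proved, for every number field, that $K_2(\O_F)$ lies in
the group generated by symbols of $S$-units as soon as $S$ contains all the primes
of norm at most $4D^{3/2}$. So $K_2(\O_F)\subset K(S_1)$. It suffices to show that
an element $c\in K(S\cup\{v\})$ with trivial tame symbol at $v$ belongs to $K(S)$.
This is the argument of Bass and Tate.

By Lemma \ref{lem:cover} there is $\pi\in U(S\cup\{v\})$ of valuation $1$ at $v$,
and then $U(S\cup\{v\})=U(S)\times\pi^\Z$. As $\{\pi,\pi\}=\{-1,\pi\}$, we have
$c\equiv\{u,\pi\}$ modulo $K(S)$ for some $u\in U(S)$. The condition on the tame
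symbol says that $u\equiv1\bmod v$. By Lemma \ref{lem:kernel} we are reduced to
the case $1-u=\pi u'$ with $u'\in U(S)$. Then $\{u,\pi\}=-\{u,u'\}\in K(S)$.
\end{proof}

Taking for $S$ the union of $S_0$ and the prime factors of the atoms, we obtain
part (1) of Theorem \ref{thm:primes}.

\section{Relations, and the bound for $K_2$}\label{sec:rel}

Put $U=U(S_0)$. Its rank $r$ is at most $Y^5$.

\begin{prop}\label{prop:rel}
Suppose that $F$ has two distinct archimedean places $\sigma$ and $\tau$. Then
$\bigwedge^2(U\otimes\R)$ is spanned by the elements $x\wedge(1-x)$, where $x$ and
$1-x$ belong to $U$ and have height at most $y$.
\end{prop}

\begin{proof}
Let $\beta$ be an alternating form on $U\otimes\R$ that vanishes on these
elements. We have to show that $\beta=0$.

Let $\mathcal X$ be the real vector space with basis $\be_w$, where $w$ runs over
the archimedean places, the primes of $S_0$ and the atoms. Put $\deg\be_w=1$ if
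$w$ is archimedean, and $\deg\be_w=\log\N w$ otherwise. In a setting with
$T\subset S_0$, the element $A_i$ defines a vector $\mathcal L(A_i)\in\mathcal X$
of degree $0$. Its archimedean coordinates are $-d_w\log|A_i|_w$, and its other
coordinates are the exponents in $\ft_i\g_i\fr_\eps\fs$.

Let $\mathcal X_0$ be the subspace of vectors of degree $0$ whose coordinates at
the atoms have sum $0$. By the unit theorem it maps onto $U\otimes\R$, and we pull
$\beta$ back to it. Let $\mathcal G$ be the set of the following vectors: the
$\be_w$ with $w\in S_0$ or with $w\ne\sigma,\tau$ archimedean, and the differences
$\be_\g-\be_{\g'}$ of two atoms. They satisfy $|\deg x|\le L^{29}$. The space
$\mathcal X_0$ is spanned by
\[
 t=\be_\tau-\be_\sigma\qquad\text{and}\qquad
 u_x=x-(\deg x)\,\be_\sigma\quad(x\in\mathcal G).
\]
Let $\|\beta\|$ be the maximum of $|\beta|$ on pairs of these vectors. We extend
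$\beta$ to $\mathcal X$ by projecting along $\be_\sigma$ and one fixed atom. Then
$|\beta(x,x')|\le\|\beta\|\,\|x\|_1\|x'\|_1$. Put
\[
 \Omega(x_1,x_2,x_3)=\beta(x_1,x_2)+\beta(x_2,x_3)+\beta(x_3,x_1)
 =\beta(x_1-x_3,x_2-x_3).
\]

If $A_1+A_2=A_3$, the elements $A_1/A_3$ and $A_2/A_3$ of $U$ have sum $1$ and
height $O(k\log y)$. So
$\Omega(\mathcal L(A_1),\mathcal L(A_2),\mathcal L(A_3))=0$. The archimedean
coordinates of $\mathcal L(A_i)$ are within $O(1/E)$ of those of $X_i$, and the
others are sums of simple functions. Each term of $\Omega$ involves two different
indices $i$. We may therefore average by means of Proposition
\ref{prop:count}(2), and we get
\begin{equation}\label{eq:mean}
 |\Omega(M_1,M_2,M_3)|\ll\frac ky\,(k\log y)^2\,\|\beta\|\ll y^{-0.9}\|\beta\| .
\end{equation}
Here $M_i$ is the sum of the vector defined by $X_i$, of $\be_{\g_i}$, and of the
mean under $\bar\mu_i$ of the vector of $\fr_\eps\fs$. For fixed $T$, $k_i$ and
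cube, this mean changes by $O(n(|s_i-s_i'|+d/E))$ in $\ell^1$-norm when $s_i$ is
replaced by $s_i'$.

Let $x,x'\in\mathcal G$ have disjoint supports. Let $T$ consist of the primes of
norm $\le z$ and the primes occurring in $x$ or $x'$, and use a batch containing
no atom of $x$ or $x'$. At each place of $T$ and each archimedean place we make
one of $X_1,X_2$ small. We choose $X_2$ at $\tau$ and at the place occurring in
$x'$, if there is one, and $X_1$ everywhere else. At a finite place the small
component has valuation $1$, and the other one is $1$. At an archimedean place the
small component is $HE^{-1/2}$, and $X_3=H$, up to rounding. The $\g_i$ are the
spare ideals, except that we take $\g_1=\g'$ if $x=\be_\g-\be_{\g'}$, and likewise
for $\g_2$ and $x'$.

We can modify this setting so as to add $u_x=x-(\deg x)\be_\sigma$ to $M_1$. It
suffices to rescale the small components of $X_1$ and, if $x=\be_\g-\be_{\g'}$, to
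replace $\g'$ by $\g$. In the same way, and independently, we can add
$x'-(\deg x')\be_\tau$ to $M_2$. At infinity we keep $X_3=H$ by adjusting the large
components. Both added vectors have degree $0$. Hence the $s_i$, and all the other
coordinates of $M_1,M_2,M_3$, change by only $O(E^{-1/3})$, and we can keep the
same $k_i$. We take the alternating sum of \eqref{eq:mean} over the four settings.
With $\eta=y^{-1/2}\|\beta\|$, this gives
\begin{equation}\label{eq:test}
 \beta(u_x,u_{x'})=(\deg x')\,\beta(u_x,t)+O(\eta).
\end{equation}

Adding to \eqref{eq:test} the same equation with $x$ and $x'$ exchanged, we find
\[
 (\deg x')\,\beta(u_x,t)+(\deg x)\,\beta(u_{x'},t)=O(\eta).
\]
Applied to the three pairs formed from three primes of $\Sigma$, this shows that
$\beta(u_x,t)=O(\eta)$ for each of these primes. Taking one of them as $x'$, we get
$\beta(u_x,t)=O(L^{29}\eta)$ for all $x\in\mathcal G$. Then \eqref{eq:test} gives
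$\beta(u_x,u_{x'})=O(L^{58}\eta)$ whenever the supports are disjoint.

There remain the pairs of differences that share exactly one atom. Their values
are, up to sign, the numbers $\Omega(\be_\g,\be_{\g'},\be_{\g''})$ for three
distinct atoms. Replacing $\g''$ by a fourth atom $\g'''$ changes this number by
$\pm\beta(\be_\g-\be_{\g'},\be_{\g''}-\be_{\g'''})=O(L^{58}\eta)$. Three such
replacements exchange two of the atoms, and this changes the sign. So these values
are $O(L^{58}\eta)$ too.

Altogether $\|\beta\|\ll L^{58}y^{-1/2}\|\beta\|$, and therefore $\beta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:primes}(2)]
By Proposition \ref{prop:gen} it suffices to bound $K(S_0)$. Let $\mu_F$ be the
group of roots of unity, whose order is $O(d^2)$. The symbols $\{\zeta,u\}$ with
$\zeta\in\mu_F$ and $u\in U$ generate a group of order at most $|\mu_F|^{r+1}$.
Since $\{u,u\}=\{-1,u\}$, the quotient of $K(S_0)$ by this group is a quotient of
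$\bigwedge^2(U/\mu_F)$, in which every $x\wedge(1-x)$ vanishes.

By Proposition \ref{prop:rel}, the elements of height at most $y$ span
$U\otimes\R$, so Lemma \ref{lem:heights} applies to $U$. In the resulting basis,
the relations of Proposition \ref{prop:rel} are integer vectors of length
$\exp(O(rL))$, and they span a sublattice of finite index. By Hadamard's
inequality (compare Gabber's lemma, \cite[\S2.1]{Soule99}), this index is at most
$\exp(O(r^3L))$. As $r\le Y^5$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $D$ is large. Let $Y=(d+\log D)^{10^6}$, and fix a nonzero
smooth function $\phi\ge0$ supported in $[\frac12,1]$. The function $\zeta_F$ has
$O(\log D+d\log(|t|+2))$ nontrivial zeros with ordinate in $[t,t+1]$. So the
explicit formula \cite[Ch.~5]{IK} and Theorem \ref{thm:qrh} give
\[
 \sum_{\mathfrak a}\Lambda(\mathfrak a)\,\phi(\N\mathfrak a/Y)
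 =Y\!\int\!\phi+O\big(Y^{31/32}(d+\log D)\big).
\]
Higher prime powers contribute $O(d\sqrt Y\log Y)$. Hence $F$ has $\gg Y/\log Y$
primes of norm at most $Y$, and Theorem \ref{thm:primes} applies. Since
$d\ll\log D$ by Minkowski's bound, this proves the result when $F$ has at least
two archimedean places.

Finally let $F$ be imaginary quadratic, and let $F'=F(\sqrt2)$. This field has two
complex places and discriminant at most $64D^2$, so the result holds for it. The
image of the transfer $K_2(\O_{F'})\to K_2(\O_F)$ contains $2K_2(\O_F)$. By Theorem
\ref{thm:primes}(1), the group $K_2(\O_F)$ can be generated by $Y^{O(1)}$ elements.
Therefore $\log|K_2(\O_F)|\le\log|K_2(\O_{F'})|+Y^{O(1)}$.
\end{proof}

\end{document}
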